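\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Th}{\Theta}
\newcommand{\be}{\beta}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bK}{\overline{\mathcal{K}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\pH}{{}^{p}\!H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pf}{Pf}
\def\<{\left\langle} \def\>{\right\rangle}
\newcommand{\qed}{\hfill\rule{3mm}{3mm}\medskip}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newtheorem{Theorem}{Theorem}
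\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}

\begin{document}
\title{On the growth rates of classical spin networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox{11.8cm}{\small
{\bf Abstract.}
We prove the conjecture of Garoufalidis and van der Veen that the total mean
curvature of a convex Euclidean polyhedron gives a growth rate of the dual
$SU_2$ spin network. For an arbitrary cubic graph, we show that a single
infinitesimally rigid Euclidean realization forces the spectral radius to
attain Abdesselam's upper bound. This decides when the bound is attained, for
all decorations outside a hypersurface. It also proves the volume conjecture
for classical spin networks on every graph with a rigid equilateral
realization, such as the dodecahedron and the Petersen graph. The proofs rest
on a noncancellation theorem for diagonals of rational functions with
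multiaffine denominator, which we obtain from mixed Hodge theory.}
\end{center}

\tableofcontents

\section{Introduction}

\subsection{Motivation}
A 6-j symbol with large spins oscillates, and its phase is the Regge action of
a Euclidean tetrahedron~\cite{PR,Roberts}. One expects the same of every planar
spin network, with the dual polyhedron in place of the tetrahedron. This is the
classical counterpart of the volume conjecture for knots, and it underlies the
use of spin networks as quantum states of geometry.

The difficulty is to bound the evaluation from below. A polyhedron with
triangular faces usually shares its edge lengths with many other surfaces,
which may be folded, self-intersecting or flexible. Each of them contributes an
oscillating term, and terms with the same frequency could cancel. We show that
the frequency of a rigid surface always survives, whatever the other surfaces
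are.

\subsection{History}
Roberts~\cite{Roberts} proved the formula of Ponzano and Regge. For general
graphs, Garoufalidis and van der Veen~\cite{GvdV} showed that the evaluations
of a dilated network have an asymptotic expansion. They conjectured that the
total mean curvature of a dual convex polyhedron appears in
it~\cite[\S1.6]{GvdV}, and supported this by computations for the tetrahedron
and the cube graph.

Abdesselam~\cite{Abd} proved a general upper bound for the exponential growth
of a spin network. The volume conjecture for classical spin networks, in the
form of~\cite[Conj.~1]{Abd}, says that this bound is attained for uniform
decorations of bridgeless graphs. He verified it for the generalized drums.

Stationary phase formulas were given by Dowdall, Gomes and Hellmann~\cite{DGH}
and by Costantino and March\'e~\cite{CM}. The rigorous formula of~\cite{CM}
requires all realizations to be nondegenerate, which already fails for the
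uniformly decorated cube graph. When it applies it is a sum over realizations,
so the question of cancellation remains.

Our starting point is Westbury's generating function~\cite{Westbury}, extended
to nonplanar graphs in~\cite{GvdV,CM} and related to the Ising model
in~\cite{BCL}. Livine and Bonzom~\cite{LB} proposed a geometric formula for
zeros of its denominator, and Lis~\cite{Lis} proved it. The computations of
\S\ref{zerosec} adapt Lis's method.

Passing from zeros of a denominator to asymptotics of coefficients is the
subject of analytic combinatorics in several variables~\cite{PWM}, where the
contributions of the critical points are again computed and added. Our
argument is global. Its ancestor is the theorem of Duistermaat and van der
Kallen~\cite{DvdK}, according to which the constant terms of the powers of a
Laurent polynomial with the origin in its Newton polytope grow at the rate of
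{\em some} critical value. We need to detect a {\em given} critical value. For
this we use Saito's theory~\cite{Saito} and a functor due to Katz~\cite{Katz}.

\subsection{Definitions and statement of results}\label{defsec}
Our conventions are those of~\cite{Abd}. Throughout, $\Ga$ is a connected cubic
ribbon graph without loops, with vertex set $V$ and edge set $E$. A decoration
$\ga\in\Z_{>0}^E$ is assumed {\em admissible and nondegenerate}: the three
values $a,b,c$ at each vertex have an even sum $2s$ and satisfy the strict
triangle inequalities.

To obtain the Penrose evaluation $\<\Ga,\ga\>^P$, one replaces each edge $e$ by
$\ga_e$ strands with a signed sum over their permutations, joins the strands at
the vertices, and gives each closed curve the value $-2$. The standard and
unitary evaluations are
\[
\<\Ga,\ga\>^S=\frac{\<\Ga,\ga\>^P}{\prod_{v}(s-a)!\,(s-b)!\,(s-c)!}\ ,
\]
\[
\<\Ga,\ga\>^U=\<\Ga,\ga\>^S\ \prod_{v}
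\left[\frac{(s-a)!\,(s-b)!\,(s-c)!}{(s+1)!}\right]^{\frac12}.
\]
The {\em spectral radius} $\rho_{\Ga,\ga}$ is the inverse of the radius of
convergence of
\[
F_{\Ga,\ga}(t)=\sum_{n\ge 0}\<\Ga,n\ga\>^S t^n\ .
\]
The upper bound of~\cite{Abd} is $\rho_{\Ga,\ga}\le\be_\Ga(\ga)$, where
\[
\be_\Ga(\ga)=\prod_{v}
\left[\frac{s^s}{(s-a)^{s-a}(s-b)^{s-b}(s-c)^{s-c}}\right]^{\frac12}.
\]
By Stirling's formula, equality fails exactly when $\<\Ga,n\ga\>^U$ decays
exponentially.

By~\cite{GvdV}, the sequence $\<\Ga,n\ga\>^U$ has an asymptotic expansion which
is a finite sum of terms $\lambda^n n^\alpha(\log n)^k h(1/n)$, with $h$ a
nonzero formal power series. The numbers $\lambda$ are its {\em growth rates}.
The expansion comes from singularity analysis of $F_{\Ga,\ga}$, which solves a
differential equation with regular singularities. Each singular point $t_0$ on
the circle of convergence contributes a nonzero series (see
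also~\cite[Ch.~VI]{FS}), with growth rate
\begin{equation}
\lambda=\frac{1}{\be_\Ga(\ga)\,t_0}\ .
\label{rate}
\end{equation}

The total mean curvature of a convex polyhedron $\Pi\subset\R^3$ is
$M(\Pi)=\frac12\sum_e\ell_e\phi_e$, where $\ell_e$ is the length of the edge
$e$ and $\phi_e\in(0,\pi)$ is its exterior dihedral angle. Our main result is
the conjecture of~\cite[\S1.6]{GvdV}.

\begin{Theorem}\label{mainthm}
Let $(\Ga,\ga)$ be a planar spin network, with counterclockwise cyclic
orderings, whose dual graph is the 1-skeleton of a convex polyhedron $\Pi$ with
edge lengths $\ga$. Then $e^{iM(\Pi)}$ and $e^{-iM(\Pi)}$ are growth rates of
$\<\Ga,n\ga\>^U$.
\end{Theorem}

For a general graph, let $H$ be the set of half-edges, and let $h'$ be the
other half of the edge containing $h$. A {\em flow} is a family
$\uu=(\uu_h)_{h\in H}$ of vectors in $\R^3$ such that $\uu_{h'}=-\uu_h$ and the
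three vectors at each vertex add up to zero. It is a {\em realization} of
$\ell\in\R_{>0}^E$ if $\|\uu_h\|=\ell_e$ for $h\in e$. When $\Ga$ is planar,
flows are the edge vectors of maps from the vertices of the dual triangulation
to $\R^3$.

Flows form a vector space $\cF$ of dimension $3(|E|-|V|+1)=|E|+3$. Let
$L:\cF\to\R^E$ be the map which lists the squared lengths. A realization of
$\ga$ is {\em rigid} if the kernel of $dL$ at that point consists of the
infinitesimal rotations. Equivalently, $dL$ is surjective there.

\begin{Theorem}\label{radiusthm}
Let $(\Ga,\ga)$ be a spin network, planar or not.
\begin{enumerate}
\item If $\ga$ has no realization, then $\rho_{\Ga,\ga}<\be_\Ga(\ga)$.
\item If $\ga$ has a rigid realization, then $\rho_{\Ga,\ga}=\be_\Ga(\ga)$.
\end{enumerate}
\end{Theorem}

Nothing is assumed in Part 2) about the other realizations.

\begin{Corollary}\label{genericcor}
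For each $\Ga$ there is a nonzero homogeneous polynomial $D_\Ga$ on $\R^E$ such
that, whenever $D_\Ga(\ga)\neq0$, one has $\rho_{\Ga,\ga}=\be_\Ga(\ga)$ if and
only if $\ga$ has a realization.
\end{Corollary}

\begin{Corollary}\label{uniformcor}
The volume conjecture $\rho_{\Ga,\ga\equiv2}=3^{3|V|/2}$ holds for every graph
with a rigid equilateral realization. This class is closed under vertex sums.
It contains the dodecahedron, the Petersen graph, the drums with $s\ge3$ sides,
and every planar graph with a proper 3-edge-coloring in which any two colors
form a Hamiltonian cycle.
\end{Corollary}

We do not prove the volume conjecture for all bridgeless graphs. By Part 1) of
Theorem~\ref{radiusthm}, that statement includes Jain's assertion~\cite{Jain}
that every bridgeless cubic graph has a flow of unit vectors in $\R^3$.

These results follow from a theorem about rational functions. A polynomial
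$Q\in\C[x_1,\ldots,x_d]$ is {\em multiaffine} if it has degree at most one in
each variable. Suppose that $Q(0)=1$. For $\ga\in\Z_{>0}^d$ and
$g\in\C[x_1^{\pm1},\ldots,x_d^{\pm1},Q^{-1}]$, expand $g$ at the origin and
form the diagonal
\[
F_g(t)=\sum_{n\in\Z}\left([x^{n\ga}]\,g\right)t^n\ .
\]

\begin{Theorem}[Noncancellation]\label{noncancel}
Let $d\ge2$, let $Q$ be multiaffine with $Q(0)=1$, and let $p\in(\C^\ast)^d$ be
a zero of $Q$ such that:
\begin{enumerate}
\item[(i)] $Q$ has no zero in the open polydisc
$\{|x_i|<|p_i|,\ 1\le i\le d\}$;
\item[(ii)] $dQ(p)\neq0$, and $p$ is a nondegenerate critical point of the
restriction of $x^\ga$ to $\{Q=0\}$.
\end{enumerate}
Then each $F_g$ converges for $0<|t|<|p^\ga|$, and is either a Laurent
polynomial or singular at $t=p^\ga$. It is singular there for $g=Q^{-1}$. If
$Q$ has integer coefficients, it is singular there for $g=Q^{-k}$, for every
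$k\ge1$.
\end{Theorem}

\begin{Remark}
The degree hypothesis matters. Take $\ga=(1,1)$ and $Q=Q_1Q_2$, with
$Q_1=1-x_1^2-x_2^2$ and $Q_2=1-(x_1+x_2)/10$. The point
$p=(2^{-1/2},2^{-1/2})$ satisfies (i) and (ii). Yet $g=x_1/Q_1+1/Q_2$ has
diagonal $(1-t/25)^{-1/2}$, because the contributions of the four critical
points on $\{Q_1=0\}$ cancel in pairs.
\end{Remark}

\section{The Pfaffian generating function}\label{pfaffsec}

An {\em angle} is a pair of half-edges at the same vertex. The edges and the
angles of $\Ga$ are the edges of a graph $\Ga^\triangle$ with vertex set $H$,
in which each vertex of $\Ga$ has become a triangle. Orient $\Ga^\triangle$.
Let $A$ and $X$ be the antisymmetric matrices, indexed by $H$, defined by
$A_{gh}=1$ for each oriented angle $(g,h)$ and by $X_{hh'}=x_e$ for each
oriented edge $e=(h,h')$. The entries not determined by these rules are zero.
The following statement is known~\cite{Westbury,GvdV,CM,BCL}. We recall its
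proof since we need the matrices.

\begin{Proposition}\label{genprop}
One has $\det(1+XA)=Q(x)^2$, where
\[
Q(x)=\sum_C\pm\prod_{e\in C}x_e\ ,\qquad Q(0)=1\ ,
\]
and $C$ runs over the 2-regular subgraphs of $\Ga$, including the empty one.
Moreover,
\begin{equation}
\<\Ga,\ga\>^S=\pm\,[x^\ga]\,Q^{-2}\ ,
\label{coeff}
\end{equation}
with a sign which may depend on $\ga$. If $\Ga$ is planar with counterclockwise
cyclic orderings, the orientation can be chosen so that all the signs in $Q$
and in (\ref{coeff}) are $+$.
\end{Proposition}

\noindent{\bf Proof:}
The determinant is the square of $Q=\pm\Pf(X)\Pf(X^{-1}+A)$. The second
Pfaffian is a signed sum over the perfect matchings of $\Ga^\triangle$. The
edges of $\Ga$ left out by such a matching form a 2-regular subgraph, and each
2-regular subgraph arises once. This gives the form of $Q$.

Attach two variables $\xi_h,\eta_h$ to each half-edge. For an oriented edge
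$e=(h,h')$, let
$\Omega_e=\partial_{\xi_h}\partial_{\eta_{h'}}-\partial_{\xi_{h'}}\partial_{\eta_h}$
be Cayley's operator. Let $c_{gh}$ be the number of strands which pass through
the angle $(g,h)$. The tensor description of spin networks
(\cite[\S4]{Abd}, \cite[\S2.2]{CM}) reads
\[
\<\Ga,\ga\>^S=\pm\prod_e\frac{\Omega_e^{\ga_e}}{\ga_e!}\
\prod_{(g,h)}\frac{(\xi_g\eta_h-\xi_h\eta_g)^{c_{gh}}}{c_{gh}!}\ .
\]
The numbers $c_{gh}$ are forced by homogeneity. Hence the right-hand side is,
up to sign, the coefficient of $x^\ga$ in
\[
\left.\exp(\partial_\xi^{\rm T}X\partial_\eta)\,\exp(\xi^{\rm T}A\eta)
\right|_{\xi=\eta=0}
=\sum_{k\ge0}{\rm tr}\ {\rm Sym}^k(X^{\rm T}A)=\det(1+XA)^{-1}\ .
\]
If $\Ga$ is planar then so is $\Ga^\triangle$, and a Kasteleyn orientation
gives all perfect matchings the same sign~\cite{Kasteleyn,Fisher}. Then $Q$ has
positive coefficients, and Westbury's theorem~\cite{Westbury}
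(see~\cite[\S1.4]{GvdV}) says that (\ref{coeff}) holds with the sign $+$.
\qed

\noindent
In particular, $Q$ is multiaffine with integer coefficients.

\section{Euclidean realizations and zeros of the Pfaffian}\label{zerosec}

Let $\ell\in\R_{>0}^E$ satisfy the strict triangle inequalities, and write
$\ell_h=\ell_e$ for $h\in e$. Each vertex $v$ determines a Euclidean triangle,
with half-perimeter $s_v$. Let $\tau_h$ be the tangent of half the angle
opposite to the side $\ell_h$. If $h_1,h_2,h_3$ are the half-edges at $v$, then
\begin{equation}
\tau_{h_1}\tau_{h_2}=1-\frac{\ell_{h_3}}{s_v}\ .
\label{tangent}
\end{equation}
Put $r_e(\ell)=\sqrt{\tau_h\tau_{h'}}$ for $e=\{h,h'\}$. Raising
(\ref{tangent}) to the power $s_v-\ell_{h_3}$ and multiplying over all angles
gives
\begin{equation}
\prod_e r_e(\ga)^{\ga_e}=\be_\Ga(\ga)^{-1}\ .
\label{radius}
\end{equation}

Write $x_e=r_e(\ell)y_e$, let $Y$ be the matrix $X$ with $y$ in place of $x$,
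and set $B_{gh}=\sqrt{\tau_g\tau_h}\,A_{gh}$. Then $Q^2=\det(1+YB)$. The matrix
$B$ is block diagonal. Its block $B_v$ at the vertex $v$ is the cross product
with a real vector $\nu_v$, whose entries satisfy $\nu_h^2=1-\ell_h/s_v$ by
(\ref{tangent}). So $\nu_v$ is a unit vector and $\|B\|=1$. We will use the
Hopf map
\[
\chi:\C^2\to\R\times\C=\R^3\ ,\qquad
\chi(\xi,\eta)=(|\xi|^2-|\eta|^2,\ 2\bar\xi\eta)\ ,
\]
which satisfies $\|\chi(z)\|=\|z\|^2$ and whose fibers are the orbits of the
unit scalars.

\begin{Lemma}\label{zerolemma}
Suppose that $Q(x)=0$ and $|x_e|\le r_e(\ell)$ for all $e$. Then
$|x_e|=r_e(\ell)$ for all $e$, the lengths $\ell$ have a realization, and the
vector $(x_e\partial_eQ(x))_{e\in E}$ is a nonzero multiple of $\ell$.
\end{Lemma}

\noindent{\bf Proof:}
Let $\xi\neq0$ satisfy $\xi=-YB\xi$. Equality must hold throughout in
$\|YB\xi\|\le\|B\xi\|\le\|\xi\|$. Therefore $\xi_v\perp\nu_v$ at each vertex,
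and $(B\xi)_h=0$ whenever $h$ lies on an edge with $|y_e|<1$.

Set $\eta=B\bar\xi$ and $z_h=(\xi_h,\eta_h)$. The vectors
$\xi_v,\ \eta_v,\ \|\xi_v\|\nu_v$ are orthogonal and have the same norm. They
are thus the columns of a multiple of a unitary matrix, and we read off
\begin{equation}
\|z_h\|^2=\frac{\|\xi_v\|^2}{s_v}\,\ell_h\ ,\qquad\qquad
\sum_{h\ {\rm at}\ v}\chi(z_h)=0\ .
\label{closure}
\end{equation}
The equation $\xi=-Y\bar\eta$ gives $|\xi_h|=|y_e||\eta_{h'}|=|\eta_{h'}|$,
since $\eta_{h'}=0$ if $|y_e|<1$. Hence $\|z_h\|=\|z_{h'}\|$. As $\Ga$ is
connected, $\|\xi_v\|^2/s_v$ is a positive constant, which we normalize to be
1. An edge with $|y_e|<1$ would have $z_h=0$, so there is none.

For unimodular $y$, the equation $\xi=-Y\bar\eta$ is equivalent to
\begin{equation}
z_{h'}=y_e\,(\bar\eta_h,-\bar\xi_h)\qquad
\mbox{for every oriented edge }e=(h,h')\ .
\label{edge}
\end{equation}
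It follows that $\chi(z_{h'})=-\chi(z_h)$. Together with (\ref{closure}), this
shows that $\uu_h=\chi(z_h)$ is a realization of $\ell$.

We have seen that a nonzero kernel vector of $1+YB$ is orthogonal to $\nu_v$
and does not vanish at $v$. So the kernel has dimension at most two. It
contains $\eta$, because $B\bar\eta=-\xi$ and (\ref{edge}) is preserved by
$(\xi,\eta)\mapsto(\eta,-\xi)$. Thus the antisymmetric matrix $\Phi=Y^{-1}+B$
has kernel spanned by $\xi$ and $\eta$. In a basis beginning with these two
vectors one sees that the differential of the Pfaffian at $\Phi$ is
$\dot\Phi\mapsto\kappa\,\xi^{\rm T}\dot\Phi\,\eta$, with $\kappa\neq0$. By
(\ref{edge}),
\[
\xi^{\rm T}\,(y_e\partial_{y_e}\Phi)\,\eta
=\frac{\xi_h\eta_{h'}-\xi_{h'}\eta_h}{y_e}=-\|z_h\|^2=-\ell_e\ .
\]
Since $Q=\pm\Pf(Y)\Pf(\Phi)$, the last assertion follows.
\qed

\begin{Lemma}\label{converselemma}
A realization $\uu$ of $\ell$ yields a zero $x$ of $Q$ with $|x_e|=r_e(\ell)$.
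Locally on $\cF$, this zero can be chosen to depend smoothly on $\uu$.
\end{Lemma}

\noindent{\bf Proof:}
Choose $z_h=(\xi_h,\eta_h)$ with $\chi(z_h)=\uu_h$. The flow condition at $v$
says that $\xi_v$ and $\eta_v$ are orthogonal, both of squared norm $s_v$. A
unit vector orthogonal to both then has entries of squared modulus
$1-\ell_h/s_v=\nu_h^2>0$. After multiplying each $z_h$ by a phase, we may take
this vector to be $\nu_v$. Then $\eta_v=e^{i\theta}B_v\bar\xi_v$ for some real
$\theta$. Multiplying the three $z_h$ by $e^{-i\theta/2}$ gives
$\eta_v=B_v\bar\xi_v$.

Since $\uu_{h'}=-\uu_h$, there is a unique phase $y_e$ for which (\ref{edge})
holds. So $\xi$ is in the kernel of $1+YB$. All the choices can be made
smoothly on a neighborhood of $\uu$.
\qed

\begin{Lemma}\label{hessianlemma}
Suppose that, for $\ell$ near $\ga$, there is a zero $p(\ell)$ of $Q$ which
depends smoothly on $\ell$ and satisfies $|p_e(\ell)|=r_e(\ell)$. Then
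$p=p(\ga)$ satisfies hypotheses (i) and (ii) of Theorem~\ref{noncancel}.
\end{Lemma}

\noindent{\bf Proof:}
By Lemma~\ref{zerolemma}, hypothesis (i) holds, $dQ(p)\neq0$, and $p$ is a
critical point of $x^\ga$ on $\{Q=0\}$. Consider the holomorphic map
$G(x)=[x_e\partial_eQ(x)]_{e\in E}$ from a neighborhood of $p$ in $\{Q=0\}$ to
$\Proj^{|E|-1}$. It is the Gauss map of the hypersurface in the coordinates
$\log x_e$. So its differential at $p$ is invertible exactly when the Hessian
of $\sum_e\ga_e\log x_e$ on the hypersurface is nondegenerate.

Lemma~\ref{zerolemma} also gives $G(p(\ell))=[\ell]$. Hence the image of $dG$
at $p$ contains the tangent space of the real projective space. Being complex
linear, $dG$ is surjective, and therefore invertible.
\qed

\section{The reduction to the noncancellation theorem}\label{reducsec}

In this section and the next we assume Theorem~\ref{noncancel}.

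\bigskip
\noindent{\bf Proof of Theorem~\ref{radiusthm}:}
If $\ga$ has no realization, then by Lemma~\ref{zerolemma} the polynomial $Q$
has no zero in the closed polydisc of radii $r_e(\ga)$. It has none in a
slightly larger polydisc either. Part 1) follows from Cauchy's estimates,
(\ref{coeff}) and (\ref{radius}).

If $\ga$ has a rigid realization, then $L$ is a submersion there. So the
lengths $\ell$ near $\ga$ have realizations which depend smoothly on $\ell$.
Lemmas~\ref{converselemma} and~\ref{hessianlemma} provide a point $p$ to which
Theorem~\ref{noncancel} applies, with $|p^\ga|=\be_\Ga(\ga)^{-1}$. The diagonal
of $Q^{-2}$ thus has radius of convergence $\be_\Ga(\ga)^{-1}$, and by
(\ref{coeff}) so does $F_{\Ga,\ga}$.
\qed

\noindent{\bf Proof of Corollary~\ref{genericcor}:}
By Sard's theorem, the lengths which have a nonrigid realization form a
semialgebraic cone of dimension less than $|E|$. Let $D_\Ga$ vanish on this
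cone, and apply Theorem~\ref{radiusthm}.
\qed

\noindent{\bf Proof of Theorem~\ref{mainthm}:}
Orient $\Ga^\triangle$ so that $Q$ has positive coefficients and
$F_{\Ga,\ga}$ is the diagonal of $Q^{-2}$. We use two known theorems.
Dehn's theorem~\cite{Dehn} says that a convex polyhedron with triangular faces
is infinitesimally rigid. Lis's theorem~\cite[Thm.~1.1]{Lis}, in the case of
such a polyhedron with edge lengths $\ell$ and exterior dihedral angles
$\phi_e$, says that the polynomial $\sum_C\prod_{e\in C}x_e$ of the dual graph
vanishes at
\[
x_e=r_e(\ell)\,e^{i\phi_e/2}\ .
\]

By Dehn's theorem, every $\ell$ near $\ga$ is the list of edge lengths of a
polyhedron $\Pi(\ell)$ close to $\Pi$ and depending smoothly on $\ell$. It is
still convex. Lis's theorem then supplies the family $p(\ell)$ required in
Lemma~\ref{hessianlemma}. By (\ref{radius}),
\[
p(\ga)^\ga=\be_\Ga(\ga)^{-1}e^{iM(\Pi)}\ .
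\]
Theorem~\ref{noncancel} shows that this point lies on the circle of convergence
of $F_{\Ga,\ga}$ and is singular. So is its complex conjugate, since the series
is real. We conclude by (\ref{rate}).
\qed

\section{Special spin networks}\label{specialsec}

For $\ga\equiv2$ one has $\be_\Ga(\ga)=3^{3|V|/2}$. To prove
Corollary~\ref{uniformcor}, it remains to exhibit rigid equilateral
realizations. We call an element of the kernel of $dL$ a {\em flex}.

\subsection{The dodecahedron and the Petersen graph}
The regular icosahedron realizes the dodecahedral graph, and it is rigid by
Dehn's theorem. The flow on an oriented edge is the difference between the
positions of the dual vertices on its left and on its right. The antipodal map
negates positions and exchanges left and right, so it preserves this flow. The
flow therefore descends to the quotient, which is the Petersen graph. A flex of
the quotient lifts to a flex of the icosahedron, and so is a rotation.

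\subsection{Planar graphs with three Hamiltonian cycles}
Suppose that any two colors of a proper 3-edge-coloring of the planar graph
$\Ga$ form a Hamiltonian cycle. Label each face by an element of $(\Z/2\Z)^2$
which records its side with respect to two of these cycles. Adjacent faces have
different labels. For $i\neq j$, the faces labelled $i$ or $j$ are those on one
side of one of the three cycles. They span a connected subgraph of the dual.

Send the faces labelled $i$ to the vertex $q_i$ of a regular tetrahedron. This
is an equilateral realization. If a flex gives the face $\varphi$ the velocity
$\dot q_\varphi$, then $\dot q_\varphi\cdot(q_i-q_j)$ is constant on the
connected subgraph just described. These six constants determine all the
velocities. So the flexes are the infinitesimal rigid motions.

\subsection{Drums and vertex sums}
The dual of the drum with $s\ge3$ sides is a bipyramid. Put its apexes at
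distance $x\in(0,\sqrt3)$. Two points at unit distance from each other and from
both apexes subtend an angle $\theta(x)$ at the axis, with
$\sin(\theta/2)=(4-x^2)^{-1/2}$. This angle increases from $\pi/3$ to $\pi$,
with $\theta'>0$. Choose an integer $k$ with $s/6<k<s/2$, and $x$ with
$\theta(x)=2\pi k/s$. The $s$ tetrahedra around the axis then close up. A flex
satisfies $s\,\theta'(x)\dot x=0$, so it moves each tetrahedron rigidly and is
trivial. This recovers~\cite[Thm.~3]{Abd} for $s\ge3$.

A vertex sum is formed by deleting one vertex from each of two graphs and
joining the three pairs of loose ends. Rigid equilateral realizations of the
two graphs can be glued after a rotation. A flex of the result is a rotation on
each piece, and the two rotations agree on the common triangle. Hence they are
equal. This completes the proof of Corollary~\ref{uniformcor}.

\section{A brief tour of mixed Hodge modules}\label{toursec}

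From now on, {\em module} means algebraic mixed Hodge module. A module $A$ has
a weight filtration $W_\bullet A$ and an underlying perverse sheaf over $\Q$,
whose complexification we denote by $A_\C$. A {\em subsheaf} is a perverse
subsheaf. The symbols $\Hom$ and $\End$ refer to morphisms of the underlying
perverse sheaves. We use the following facts from Saito's
theory~\cite{Saito,Saito2}; see also~\cite[Ch.~14]{PS}.

\begin{enumerate}
\item[(H1)] Modules form an abelian category in which every object has finite
length. The six operations lift to its derived category and give back Deligne's
mixed Hodge structures on cohomology. Direct images $Rf_\ast$ do not decrease
weights, and $Rf_!$ do not increase them.
\item[(H2)] A pure module is semisimple, and so is its underlying perverse
sheaf, over $\Q$ and over $\C$.
\item[(H3)] For modules $A,B$, the space $\Hom(A,B)$ has a mixed Hodge
structure, and the evaluation $\Hom(A,B)\otimes A\to B$ is a morphism of
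modules. If $A$ and $B$ are pure of weights $a$ and $b$, then $\Hom(A,B)$ is
pure of weight $b-a$. (The first statement is adjunction, and the second is the
theorem of the fixed part.)
\item[(H4)] If $j:U\to T$ is the complement of a hypersurface in a smooth
variety of dimension $d$, then $Rj_\ast\Q_U[d]$ is a module of weights $\ge d$,
with $W_d=\Q_T[d]$. Near a smooth point of the hypersurface its weights are $d$
and $d+1$.
\item[(H5)] Let a module $A$ on $\C^\ast$ be equal to $\mathbb{V}[1]$ near
$\infty$, where $\mathbb{V}$ is a variation of mixed Hodge structure. Then
$H^{-1}(\{|t|>R\},A)$, for large $R$, is the monodromy invariant part of the
limit mixed Hodge structure of $\mathbb{V}$. The Hodge filtration of this limit
has the same ranks as that of $\mathbb{V}$.
\end{enumerate}

Let $k:\C^\ast\to\Proj^1\setminus\{0\}$ be the inclusion. For a perverse sheaf
$A$ on $\C^\ast$ and large $R$, put
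\[
\Th(A)=H^0(\Proj^1\setminus\{0\},k_!A)=H^0(\C^\ast,\{|t|>R\};A)\ .
\]
This is Katz's fiber functor~\cite{Katz}, with $0$ and $\infty$ exchanged. If
$A$ is a module, then $\Th(A)$ is a mixed Hodge structure.

\begin{Lemma}\label{katzlemma}
The groups $H^i(\Proj^1\setminus\{0\},k_!A)$ vanish for $i\neq0$, so $\Th$ is
exact. It kills shifted local systems on $\C^\ast$.
\end{Lemma}

\noindent{\bf Proof:}
The groups vanish for $i>0$ by Artin's theorem, since $k_!A$ is perverse on an
affine line. They vanish for $i<-1$ by the definition of perversity. For $i=-1$
we get the sections of $\mathcal{H}^{-1}(k_!A)$. Such a section is zero near
$\infty$, and $\mathcal{H}^{-1}$ of a perverse sheaf on a curve has no sections
with finite support, so it is zero everywhere. Finally, $\C^\ast$ retracts onto
$\{|t|>R\}$.
\qed

\section{Proof of the noncancellation theorem}\label{mainsec}

The diagonals $F_g$ are periods of a family of tori. We will show that these
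periods, modulo Laurent polynomials, are governed by a perverse sheaf with a
{\em smallest} nonzero subsheaf. The critical point $p$ produces a singularity
in that subsheaf, and hence in every nontrivial diagonal.

\subsection{Preparation}
Let $T=(\C^\ast)^d$ and $Z=\{Q=0\}\subset T$, and let $j:U=T\setminus Z\to T$
be the inclusion. Put
\[
f(x)=x^\ga\ ,\qquad t_0=f(p)\ ,\qquad \Delta^\ast=\{0<|t|<|t_0|\}\ ,\qquad
|\ga|=\textstyle\sum_i\ga_i\ .
\]
For $t\in\Delta^\ast$, let
\[
C_t=\left\{x\in f^{-1}(t)\ :\ |x_i|=|p_i|\,|t/t_0|^{1/|\ga|}
\ \mbox{ for all }i\right\}\ .
\]
These compact oriented $(d-1)$-manifolds form a fiber bundle over
$\Delta^\ast$, and they lie in $U$ by (i). With
$dx/x=\bigwedge_i dx_i/x_i$, Cauchy's formula gives
\begin{equation}
F_g(t)=\frac{1}{(2\pi i)^{d-1}}\int_{C_t}g\,\frac{dx/x}{df/f}\ .
\label{period}
\end{equation}
In particular, $F_g$ converges on $\Delta^\ast$.

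Consider the module
\[
\cK=\pH^0\left(Rf_\ast Rj_\ast\Q_U[d]\right)
\]
on $\C^\ast$. The higher perverse cohomology vanishes, since $f\circ j$ is
affine. So integration over the $C_t$ defines a morphism of perverse sheaves
\[
\si:\cK|_{\Delta^\ast}\longrightarrow\Q_{\Delta^\ast}[1]\ .
\]
Let $O\subset\C^\ast$ be a connected open set containing $\Delta^\ast$. We say
that a subsheaf $N\subset\cK_\C$ {\em extends to} $O$ if the restriction of
$\si$ to $N$ is induced by a morphism $N|_O\to\C_O[1]$. Since $\C_O[1]$ is
simple, a morphism to it which vanishes on a nonempty open set is zero.
Extensions are thus unique, and the property passes to subsheaves and to finite
sums. We say that $N$ {\em extends across} $t_0$ if it extends to
$\Delta^\ast\cup D_\delta$ for some $\delta>0$, where
$D_\delta=\{t_0e^{-s}:s\in\C,\ |s|<\delta\}$.

Under the Riemann--Hilbert correspondence~\cite{HTT}, $\cK_\C$ is the
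Gauss--Manin module $\cN=H^{d-1}_{\rm dR}(U/\C^\ast)$, which is regular
holonomic. The integrand in (\ref{period}) defines a section $[g]$ of $\cN$.
Let $N_g\subset\cK_\C$ correspond to the $\mathcal{D}$-submodule generated by
$[g]$. Morphisms $N_g|_O\to\C_O[1]$ are the holomorphic functions on $O$ killed
by the annihilator of $[g]$, and by (\ref{period}) $\si$ is a constant multiple
of $F_g$. Therefore:

\medskip
\noindent{\bf Key observation:}
$N_g$ extends to $O$ if and only if $F_g$ continues holomorphically to $O$. If
this holds for $O=\C^\ast$, then $F_g$ is a Laurent polynomial, by regularity
at $0$ and $\infty$.

\medskip
By Lemma~\ref{katzlemma},
\[
\Th(\cK)=H^d\left(U,\ U\cap\{|f|>R\};\ \Q\right)\ .
\]
Let $c:\Th(\cK)\to\Q$ be evaluation on a small torus $|x_i|=\epsilon$ around
the origin. Equivalently, $c$ is the composite
\[
\Th(\cK)\longrightarrow H^0(\Delta^\ast,\cK)
\stackrel{\si}{\longrightarrow}H^1(\Delta^\ast,\Q)=\Q\ .
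\]
Since $\Th$ is exact, there is a largest submodule $\cK_0\subset\cK$ such that
$c$ vanishes on $\Th(\cK_0)$. We put $\bK=\cK/\cK_0$.

\begin{Lemma}\label{triviallemma}
The subsheaf $(\cK_0)_\C$ extends to $\C^\ast$, and $\bK$ has weights
$\ge d+1$.
\end{Lemma}

\noindent{\bf Proof:}
Let $N=(\cK_0)_\C$, and let $\Delta_0^\ast$ be a punctured disc around $0$ on
which $N$ is a shifted local system. There is an exact sequence
\[
\Th(N)\longrightarrow H^0(\Delta_0^\ast,N)\simeq H^1_c(\Delta_0^\ast,N)
\longrightarrow H^1_c(\C^\ast,N)\ .
\]
By Verdier duality, a morphism $N|_O\to\C_O[1]$ is the same as a linear form on
$H^1_c(O,N)$, for any open set $O$. The form defined by $\si$ on the middle
term kills the image of $\Th(N)$. So it comes from a form on the last term. The
resulting morphism on $\C^\ast$ agrees with $\si$ on $\Delta_0^\ast$, hence on
$\Delta^\ast$.

The map $f:T\to\C^\ast$ is a fiber bundle, so $\pH^0Rf_\ast\Q_T[d]$ is a
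shifted local system. Its image in $\cK$ is killed by $\Th$ and therefore lies
in $\cK_0$. By (H1) and (H4), the quotient of $\cK$ by this image has weights
$\ge d+1$.
\qed

\subsection{The critical point}
This is the only step which uses hypothesis (ii).

\begin{Lemma}\label{locallemma}
There is a submodule $\cS\subset\cK$ of weights $\le d+1$ such that $\cS_\C$
does not extend across $t_0$.
\end{Lemma}

\noindent{\bf Proof:}
Let $\cW=W_{d+1}(Rj_\ast\Q_U[d])$, and let $\cS$ be the image of the natural
morphism $\pH^0Rf_!\cW\to\cK$. By (H1) it has weights $\le d+1$.

Near $p$, use the coordinates $(s,y)$ defined by
\[
x_i=p_i\exp\left(y_i-s/|\ga|\right)\ ,\qquad\textstyle\sum_i\ga_iy_i=0\ ,
\]
so that $f=t_0e^{-s}$. By (ii), $Z$ is locally a graph $s=h(y)$, where $h(0)=0$
and $h$ has a nondegenerate critical point at $0$. By (i),
\begin{equation}
{\rm Re}\ h(y)\le0\qquad\mbox{for small purely imaginary }y\ .
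\label{negative}
\end{equation}
Choose holomorphic coordinates $w$ in which $h=w_1^2+\cdots+w_{d-1}^2$, and let
$\Lambda$ be the locus where $w$ is real. For small $\delta$, consider the
half-ball
\[
\Sigma=\{(s,y)\ :\ y\in\Lambda,\ \ s\in\R,\ \ h(y)\le s<\delta\}\ .
\]
It is proper over $D=D_\delta$, and its image is the slit
$I=\{t_0e^{-s}:0\le s<\delta\}$.

The intersection $\Sigma\cap U$ is a closed orientable submanifold of
$U\cap f^{-1}(D)$, of real codimension $d$. By (H4), $\cW$ coincides with
$Rj_\ast\Q_U[d]$ near $\Sigma$. So the Thom class of $\Sigma\cap U$ belongs to
$H^0_\Sigma(f^{-1}(D),\cW)$. By properness it gives a class in
$H^0_I(D,Rf_!\cW)$. For small $\delta$, cohomology of $D$ with supports in $I$
is the vanishing cycle functor at $t_0$, which is exact for the perverse
$t$-structure. We therefore obtain a class
\[
\theta\in H^0_I(D,\cS)\ .
\]

Put $D'=D\cap\Delta^\ast$. Restricting $\theta$ to $D'$ and applying $\si$
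gives an element of $H^1_I(D',\Q)\simeq\Q$. It is the intersection number of
$C_t$ with $\Sigma\cap f^{-1}(t)$ inside the fiber, for
$t\in I\setminus\{t_0\}$. Near $p$, the manifold $C_t$ is the locus where $y$
is purely imaginary. On $\Lambda\setminus\{0\}$ one has $h>0$, so by
(\ref{negative}) the only intersection point is $y=0$. The real part of the
Hessian of $h$ is positive definite on the tangent space of $\Lambda$, and
negative semidefinite on that of $C_t$. Hence the intersection is transverse,
and the number is $\pm1$.

If $\cS_\C$ extended to $\Delta^\ast\cup D$, this element would be the
restriction of a class in $H^1_I(D,\C)$. That group is zero, because $D$ and
$D\setminus I$ are both contractible. Since $\delta$ can be arbitrarily small,
the lemma follows.
\qed

\noindent
By Lemma~\ref{triviallemma}, $\cS$ is not contained in $\cK_0$. In particular,
$\bK\neq0$.

\subsection{The top weight}
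This step is where the degree hypothesis enters the Hodge theory.

\begin{Lemma}\label{hodgelemma}
One has $F^{d+1}\Th(\cK)=0$, and $F^d\Th(\cK)$ is either zero or spanned by the
class of $\omega=Q^{-1}dx/x$. Consequently, $\Th(\cK)$ has weights $\le2d$, and
$\Gr^W_{2d}\Th(\cK)$ is of type $(d,d)$ and has dimension at most one. The form
$c$ vanishes on $W_{2d-1}\Th(\cK)$.
\end{Lemma}

\noindent{\bf Proof:}
Choose a smooth projective compactification $\overline U$ of $U$, whose
boundary $J$ is a simple normal crossing divisor, which maps to $(\Proj^1)^d$,
and on which $f$ becomes a morphism to $\Proj^1$. Since $Q(0)=1$, we can take
the map to $(\Proj^1)^d$ to be an isomorphism near the origin. Let $J_\infty$
be the union of the components of $J$ on which $f=\infty$, and let $J'$ be the
union of the others. By proper base change,
\[
\Th(\cK)=H^d(\overline U\setminus J',\ J_\infty\setminus J';\ \Q)\ .
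\]
This group and its Hodge filtration are computed by the complex
$\Omega^\bullet_{\overline U}(\log J)(-J_\infty)$, filtered by
degree~\cite{PS}. So $F^{d+1}=0$. Moreover, $F^d$ is spanned by the $d$-forms
which are regular on $U$ and along $J_\infty$, with at most simple poles along
$J'$.

Write such a form as $a\,\omega$, with $a$ regular on $U$. The condition along
$Z$ shows that $a$ is regular on $T$. The condition along $x_i=0$, where $Q$
does not vanish identically, shows that $a$ is a polynomial. The divisor
$x_i=\infty$ belongs to $J_\infty$, since $\ga_i>0$. Regularity there requires
\[
\deg_{x_i}a<\deg_{x_i}Q\le1\ .
\]
Thus $a$ is a constant. The statements on weights follow by Hodge symmetry.

Finally, $c$ factors through $H^d(U,\Q)$, on which it is the iterated residue
at the origin. This is a morphism of mixed Hodge structures to $\Q(-d)$, so it
kills $W_{2d-1}$.
\qed

\subsection{The smallest subsheaf}
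Let $\cM$ be the first nonzero step of the weight filtration of $\bK$. By
Lemmas~\ref{triviallemma} and~\ref{locallemma}, it is $W_{d+1}\bK$.

\begin{Proposition}\label{socleprop}
The module $\cM$ is simple, and every nonzero subsheaf of $\bK_\C$ contains
$\cM_\C$.
\end{Proposition}

\noindent{\bf Proof:}
Let $A$ be a nonzero submodule of $\bK$. By the maximality of $\cK_0$, the form
$c$ does not vanish on $\Th(A)$. Lemma~\ref{hodgelemma} then shows that
$\Gr^W_{2d}\Th(A)\neq0$. As $\Gr^W_{2d}\Th(\bK)$ is at most a line and $\Th$ is
exact, $\bK$ cannot contain a direct sum of two nonzero submodules. By (H2),
$\cM$ is therefore simple, and every nonzero submodule contains it. In
addition, $\Gr^W_{2d}\Th(\cM)$ is a line, and $\Th(\bK/\cM)$ has weights $<2d$.
It remains to pass from submodules to subsheaves.

Let $G=\Gr^W(\bK/\cM)$, whose weights exceed that of $\cM$. We claim that
$\Hom(G,\cM)=0$. Otherwise the evaluation is onto the simple module $\cM$, and
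we get a surjection
\[
\Hom(G,\cM)\otimes\Th(G)\longrightarrow\Th(\cM)\ .
\]
By (H3) the first factor has negative weights, and the second has weights
$<2d$. This is impossible, since the weight $2d$ occurs in $\Th(\cM)$.

Next we claim that $\Hom(G,\bK)=0$. Otherwise the image of the evaluation is a
nonzero submodule, and so contains $\cM$. As a perverse sheaf, this image is a
quotient of a sum of copies of $G$. It is semisimple by (H2), so it surjects
onto $\cM$. This contradicts the first claim.

A simple subsheaf of $\bK_\C$ which is not inside $\cM_\C$ would be a
composition factor of $(\bK/\cM)_\C$, hence a direct summand of $G_\C$. It
would give a nonzero element of $\Hom(G,\bK)\otimes\C$. Thus all simple
subsheaves lie in $\cM_\C$.

Finally, the algebra $\End(\cM)$ is pure of weight $0$ and acts on the line
$\Gr^W_{2d}\Th(\cM)$. The kernel $\mathfrak a$ of this character is a Hodge
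substructure. So $\mathfrak a\cM$ is a submodule, and
$\Th(\mathfrak a\cM)=\mathfrak a\,\Th(\cM)$ has weights $<2d$. Hence
$\mathfrak a\cM=0$, that is, $\mathfrak a=0$ and $\End(\cM)=\Q$. The semisimple
sheaf $\cM_\C$ is therefore simple, which proves the proposition.
\qed

\subsection{Conclusion}
The image of $\cS$ in $\bK$ is a nonzero submodule of weights $\le d+1$, so it
is $\cM$. Now take any $g$.
\begin{itemize}
\item If $N_g\subset(\cK_0)_\C$, then $F_g$ is a Laurent polynomial, by
Lemma~\ref{triviallemma} and the key observation.
\item Otherwise, Proposition~\ref{socleprop} gives
$\cS_\C\subset N_g+(\cK_0)_\C$. The second summand extends across $t_0$ and
$\cS_\C$ does not. Hence $N_g$ does not, and $F_g$ is singular at $t_0$.
\end{itemize}
This proves the dichotomy in Theorem~\ref{noncancel}.

Let us show that $g=Q^{-1}$ is in the second case. Since
$\Gr^W_{2d}\Th(\bK)\neq0$, Lemma~\ref{hodgelemma} and the strictness of the
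Hodge filtration show that $\omega$ gives a nonzero class in $F^d\Th(\bK)$.
Consider the exact sequence
\[
H^{-1}(\{|t|>R\},\bK)\longrightarrow\Th(\bK)\longrightarrow H^0(\C^\ast,\bK)\ .
\]
Near $\infty$, the variation underlying $\bK$ is a quotient of
$H^{d-1}(U\cap f^{-1}(t))$. These fibers have dimension $d-1$, so by (H5) the
first term has $F^d=0$. The class of $\omega$ in $H^0(\C^\ast,\bK_\C)$ is
therefore nonzero. In de Rham terms, this class is represented by the image of
the section $[Q^{-1}]\,dt/t$ of $\cN\otimes\Omega^1$. It would vanish if
$N_{Q^{-1}}$ were contained in $(\cK_0)_\C$. So $F_{Q^{-1}}$ is singular at
$t_0$.

Suppose finally that $Q$ has integer coefficients, and let $k\ge1$. By what we
just proved, there is an $m\ge1$ such that $b=[x^{m\ga}]\,Q^{-1}\neq0$. For a
prime $q\ge k$,
\[
Q(x)^{-k}\equiv Q(x)^{q-k}\ Q(x_1^q,\ldots,x_d^q)^{-1}\pmod q\ .
\]
The polynomial $Q^{q-k}$ has degree less than $q$ in each variable. Its only
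monomial with all exponents divisible by $q$ is the constant term $1$. Hence
\[
[x^{qm\ga}]\,Q^{-k}\equiv b\pmod q\ .
\]
Infinitely many primes do not divide $b$, so $F_{Q^{-k}}$ is not a Laurent
polynomial. By the dichotomy, it is singular at $t_0$.
\qed

This completes the proof of Theorem~\ref{noncancel}, and with it the proofs of
Theorems~\ref{mainthm} and~\ref{radiusthm}.

Two questions remain open here. First, Theorem~\ref{mainthm} shows that the
series multiplying $e^{\pm inM(\Pi)}$ are nonzero, but does not give their
leading terms, to which other realizations may contribute. Second, rigidity is
used only to build the compact half-ball of Lemma~\ref{locallemma}. A
continuous family of realizations has a complexification which escapes to
infinity, and we do not know whether the lemma always holds in that situation.
If it did for the polynomials of \S\ref{pfaffsec}, the rest of the argument
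would give $\rho_{\Ga,\ga}=\be_\Ga(\ga)$ for every decoration with a
realization.

\end{document}
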